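\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FCC}{L_{\mathrm F}}
\newcommand{\BCC}{L_{\mathrm B}}
\newcommand{\ZF}{Z_{\mathrm F}}
\newcommand{\ZB}{Z_{\mathrm B}}
\newcommand{\V}{\mathcal V}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Theta and Epstein minima by symmetrization]
{On the Sarnak--Str\"ombergsson conjecture: a proof by symmetrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Theta(\alpha,L)$ and $E(L,s)$ denote the theta and Epstein zeta
functions of a lattice $L\subset\R^3$ of covolume one. Luo and Wei showed
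that $\Theta(\alpha,\cdot)$ is minimized by the FCC lattice for $\alpha>1$,
by the BCC lattice for $\alpha<1$ and by both for $\alpha=1$, and that FCC
minimizes $E(\cdot,s)$ for $s>3/2$. Their proof verifies inequalities on
more than seven million parameter boxes. We prove both theorems, with all
equality cases, by an argument that can be checked with a calculator.
Averaging a planar inequality with Selling's parameters as weights allows us
to symmetrize a minimizer, and two convexity arguments then identify it.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns the two lattice sums
\[
 \Theta(\alpha,L)=\sum_{v\in L}e^{-\pi\alpha|v|^2}\quad(\alpha>0),
 \qquad
 E(L,s)=\sum_{v\in L\setminus\{0\}}|v|^{-2s}\quad(s>3/2).
\]
The letter $L$ always stands for a lattice of covolume one in $\R^3$, with
dual $L^*$, and $\cong$ means equality up to an orthogonal map. Put
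$\rho=2^{1/3}$ and $\Lambda=\Z^3\cup(\Z+\frac12)^3$. The FCC and BCC
lattices are
\[
 \FCC=\rho^{-1}\{x\in\Z^3:x_1+x_2+x_3\text{ even}\},\qquad
 \BCC=\FCC^*=\rho\Lambda .
\]

\subsection{Main results}
The following two theorems were conjectured by Sarnak and Str\"ombergsson
\cite[(43)--(44)]{SS} and first proved by Luo and Wei \cite{LW}.

\begin{theorem}[Theta function]\label{thm:theta}
Up to $\cong$, the minimizers of $\Theta(\alpha,\cdot)$ are exactly
\begin{enumerate}
\item $\FCC$, if $\alpha>1$;
\item $\BCC$, if $0<\alpha<1$;
\item $\FCC$ and $\BCC$, if $\alpha=1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Epstein zeta function]\label{thm:epstein}
If $s>3/2$ and $L\not\cong\FCC$, then $E(L,s)>E(\FCC,s)$.
\end{theorem}

We derive both from one quantitative inequality. Write
\[
 u=\pi\rho\alpha,\qquad q=e^{-u},\qquad u_0=\pi\rho=3.95815\ldots,
\]
and measure the distance from $L$ to FCC by
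\[
 \psi(L)=\min\{\tfrac13\tr(S^TS)-1:\ S\in GL(3,\R),\ S\FCC=L\}.
\]
This function is continuous. By the AM--GM inequality it is nonnegative and
vanishes only for $L\cong\FCC$. With $y_+=\max\{y,0\}$, set
\[
 \chi(L)=\min\{\psi(L),0.009\},\qquad \sigma(u)=\min\{(u-4.4)_+,3\}.
\]

\begin{theorem}[Quantitative theta comparison]\label{thm:quant}
For $\alpha\ge1$,
\[
 J(\alpha,L):=\Theta(\alpha,L)-\Theta(\alpha,\FCC)-12\,q\,\sigma(u)\chi(L)\ge0 .
\]
Equality holds exactly when $L\cong\FCC$, or when $\alpha=1$ and
$L\cong\BCC$.
\end{theorem}

The planar analogue of Theorem~\ref{thm:theta} is due to Montgomery
\cite{Mon}. In dimension three, local minimality was studied by Ennola
\cite{Enn} and B\'etermin \cite{Bet}, and layered and orthorhombic families
by B\'etermin--Petrache \cite{BP}. The global results are the height theorem
of \cite{SS}, the theorems of \cite{LW}, the Coulomb case by
Muratov--Novaga \cite{MN}, and the range $0<s<3/2$ by Qiu--Cheng--Hao--Liu
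\cite{QCHL}. All of them combine local estimates with a computer
subdivision of the five-dimensional space of shapes. Like \cite{LW}, we do
not treat $s<3/2$.

\subsection{Proof strategy and context}
We minimize $J$ over $\alpha\ge1$ and $L$ together, and represent a
minimizer by a Selling-reduced quadratic form on $\Lambda$. There are three
steps.
\begin{enumerate}
\item A planar inequality, summed over six planar sublattices, bounds the
trace of the form.
\item Under this bound, deleting the off-diagonal entries lowers $J$.
\item Among diagonal forms, convexity leaves only FCC and BCC.
\end{enumerate}
The first two steps replace the subdivision. For the Epstein function we
add one estimate near BCC and compare six integrals. This treats all
exponents at once.

Selling's parameters \cite{Sel,CS} were used for a three-dimensional
optimization problem by Barnes and Sloane \cite{BS}. Joint minimization
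over scale and shape, trace neighbourhoods, and extension in the scale by
convexity all appear in the four-dimensional paper of Luo and Wei
\cite{LW4}. As in \cite{LW}, our local estimates keep two shells and bound
the others by convexity. Logarithmic derivatives of Jacobi theta functions
are a standard tool for orthorhombic families \cite{Mon,FS,BP}, and the
split Mellin formula is that of \cite{SS}. No estimate from these papers is
assumed. Every decimal below comes from evaluating an explicit function of
one variable, or a rapidly convergent series, at a stated point.

\subsection{Outline of the paper}
Section~\ref{sec:red} fixes the coordinates. Sections~\ref{sec:trace},
\ref{sec:sym} and~\ref{sec:diag} carry out the three steps and prove
Theorems~\ref{thm:quant} and~\ref{thm:theta}. Section~\ref{sec:eps} proves
Theorem~\ref{thm:epstein}, using integrals evaluated in
Appendix~\ref{app}.

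\section{Selling reduction and lattice geometry}\label{sec:red}

This section introduces reduced forms, expresses $\psi$ in terms of them,
and lists the shells of the two reference lattices.

\subsection{Reduced forms}
Identify $L$ linearly with $\Lambda$. Then $\pi\alpha|v|^2$ becomes a form
$G[x]=x^TGx$ with
\[
 G=\begin{pmatrix}A&g_3&g_2\\g_3&B&g_1\\g_2&g_1&C\end{pmatrix},\qquad
 \det G=2u^3 .
\]
Every positive form arises from some pair $(\alpha,L)$. We therefore regard
$u,\psi,\chi,J$ and $Z=\Theta-1$ as functions of $G$. FCC is represented by
$\diag(u,u,2u)$ and BCC by $\rho uI$. We also write
\[
 (A_1,A_2,A_3)=(A,B,C),\qquad m=\tfrac14(A+B+C),\qquad Y=m-u .
\]

Let $v_1,\dots,v_4$ be the vectors $\frac12(\pm1,\pm1,\pm1)$ with an even
number of minus signs. They generate $\Lambda$ and sum to zero. With
$p_{ij}=-v_i^TGv_j$ we have
\begin{equation}\label{eq:selling}
 G\Bigl[\sum n_iv_i\Bigr]=\sum_{i<j}p_{ij}(n_i-n_j)^2,\qquad
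 \sum_{i<j}p_{ij}=2m .
\end{equation}
Selling's theorem states that every three-dimensional lattice is generated
by four vectors with sum zero and pairwise nonpositive inner products
\cite{Sel}, \cite[Theorem~8]{CS}. So every pair $(\alpha,L)$ has a
\emph{reduced} form, by which we mean that all $p_{ij}\ge0$ and
$A\le B\le C$.

The six numbers $p_{ij}$ are $\frac14(B+C-A\pm2g_1)$ and their cyclic
analogues. Hence the diagonal part of a reduced form is reduced. Together
with Hadamard's inequality, this shows that a reduced form with $u\ge u_0$
satisfies
\begin{equation}\label{eq:basic}
 \tfrac43m\le C\le2m,\qquad m\ge\tfrac34\rho u>3.74 .
\end{equation}
The set $\V=\{v_1,v_2,v_3,v_4,e_1,e_2,e_3\}$ represents the seven nonzero
classes of $\Lambda/2\Lambda$. Up to sign, its elements are the nonzero
sums $\sum n_iv_i$ with $n_i\in\{0,1\}$. By \eqref{eq:selling}, each of them
minimizes a reduced form on its class.

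\begin{lemma}[Distance to FCC]\label{lem:psi}
If $G$ is reduced, then $u(1+\psi)\le\bar n:=(2A+2B+C)/6$, with equality
when $G$ is diagonal.
\end{lemma}
\begin{proof}
The minimal vectors of $\diag(u,u,2u)$ are $\pm v_i,\pm e_1,\pm e_2$, and
the mean of $G$ over them is $\bar n$. By the cubic symmetry of FCC,
$u(1+\psi)$ is the least mean of $G$ over an image of these vectors under an
automorphism of $\Lambda$. Such an image meets six different classes, so
its mean is at least the mean of the six smallest values of $G$ on $\V$.
For diagonal $G$ these values are $m,m,m,m,A,B$.
\end{proof}

\subsection{The reference sums}
The values of $Z$ at FCC and BCC are
\[
 \ZF(u)=\sum_{n\ge1}N_nq^n,\qquad \ZB(u)=\sum_{n\ge1}M_ne^{-n\rho u/4}.
\]
Here $N_1,\dots,N_5=12,6,24,12,24$, and the nonzero $M_n$ with $n<32$ are
\[
\begin{array}{c|cccccccccc}
n&3&4&8&11&12&16&19&20&24&27\\\hline
M_n&8&6&12&24&8&6&24&24&24&32
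\end{array}
\]
Two coordinates of a vector in a shell determine the third up to sign.
Hence $N_n,M_n\le30n$, which suffices for all series remainders below. For
$u\ge u_0$ we have $q<0.0191$ and
\begin{equation}\label{eq:ref}
 \frac{\ZF}{2q}\le6+3.232q,\qquad
 \nu:=-\frac{\ZF'(u)}{12q}=1+q+6q^2+\dots\le1.0214 .
\end{equation}
For $u\ge4.4$ we have $\nu\le1+1.08q\le1.0133$.

\section{Planar averaging and the trace bound}\label{sec:trace}

The main result of this section is an inequality for the seven vectors of
$\V$. It requires no closeness to FCC or BCC.

\begin{proposition}[Seven-vector inequality]\label{prop:seven}
Let $G$ be reduced, with $u\ge u_0$ and $Y\ge0$. Put $U=u+2Y$, $w=Y/U$ and
$y_v=(G[v]-u)/U$. Then
\[
 \sum_{v\in\V}e^{u-G[v]}\,(1-y_v)e^{y_v}\ \ge\ 6+3w(u-3+2w).
\]
\end{proposition}

Since $(1-y)e^y\le1$, a form that competes with FCC must have small $Y$.

\begin{corollary}[Trace bound]\label{cor:trace}
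Let $G$ be reduced, with $u\ge u_0$ and $J(G)\le0$. Then
\[
 Y\le0.064\quad(u\le4.4),\qquad Y\le0.0128\min\{u,7.4\}\quad(u\ge4.4).
\]
Moreover $A\ge\frac34m>2.8$, and $G[v_i]\le m+2.45$ for every $i$.
\end{corollary}

Both statements rest on the following planar estimate.

\begin{lemma}[Planar inequality]\label{lem:plane}
Let $0\le x_1\le x_2\le x_3\le x_1+x_2$, and put
$H=2\sum_{i<j}x_ix_j-\sum x_i^2$. For $\beta\ge2.9$,
\[
 \sum_{i=1}^3e^{\beta(1-x_i)}\ge3+\frac\beta2(3-H).
\]
\end{lemma}
\begin{proof}
With $y_i=1-x_i$, the claim is equivalent to
\begin{equation}\label{eq:plane}
 \sum\varphi(y_i)+\tfrac12\Bigl(\sum y_i\Bigr)^2\ge0,\qquad
 \varphi(y)=\frac{e^{\beta y}-1}\beta-y-y^2 .
\end{equation}
Since $\varphi$ is nondecreasing in $\beta$, we take $\beta=2.9$.

Suppose first that $x_2\ge1.42$. We show that
$e^{2.9(1-x_1)}+1.45H\ge7.35$, using
\[
 H=4x_1x_2-(x_1+x_2-x_3)^2\ge x_1(4x_2-x_1).
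\]
If $x_1\ge1.3$, then $H\ge3x_1x_2>5.5$, which suffices. On $[0,1.3]$ the
function $e^{2.9(1-x)}+1.45x(5.68-x)$ is convex. At $x=0.745$ its value
exceeds $7.42$ and its slope has absolute value below $0.01$. So it exceeds
$7.35$ on the whole interval.

Now let $x_2\le1.42$, and put $t=y_1+y_2$ and $z=-y_3$, so that $t\le1-z$.
The quotient $\varphi(y)/y^2$ is increasing. It equals $0.45$ at $0$, is
positive at $-0.42$, and exceeds $-0.154$ at $-0.65$. The left side of
\eqref{eq:plane} is therefore at least
\[
 0.225\,t_+^2+\tfrac12(t-z)^2+\varphi(-z),
\]
which is nonnegative for $z\le0$. For $z>0$ the sum of the first two terms
is convex in $t$, with minimum $9z^2/58>0.155z^2$ at $t=20z/29$. This
settles $z\le0.65$. For $z\ge0.65$ the minimum over $t\le1-z$ is at
$t=1-z$, where the expression equals
\[
 0.225(1-z)_+^2+z^2-z+\tfrac12+\frac{e^{-2.9z}-1}{2.9}.
\]
At $z=0.65$ this has value above $0.007$ and slope above $-0.01$. Its second
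derivative is at least $2$, so it stays positive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seven}]
Let $\{i,j,k,l\}=\{1,2,3,4\}$. Up to sign, the elements of $\V$ whose value
in \eqref{eq:selling} does not involve $p_{ij}$ are $v_k$, $v_l$ and
$v_k+v_l$. Their values are $a+b$, $a+c$ and $b+c$, where
\[
 a=p_{kl},\qquad b=p_{ik}+p_{jk},\qquad c=p_{il}+p_{jl}.
\]
After division by $u$ and ordering, they satisfy the hypothesis of
Lemma~\ref{lem:plane}, with $H_{ij}=4D_{ij}/u^2$. Here $D_{ij}=ab+bc+ca$ is
the Gram determinant of $v_k,v_l$.

The Gram determinant of $v_i,v_k,v_l$ equals $u^3/2$ and is a homogeneous
cubic in the six parameters. The parameter $p_{ij}$ enters only through the
entry $G[v_i]$, so the partial derivative in $p_{ij}$ is $D_{ij}$. Euler's
identity gives $\sum p_{ij}H_{ij}=6u$.

Multiply the six planar inequalities by $p_{ij}$ and add them. By
\eqref{eq:selling}, a vector $v\in\V$ receives total weight $2m-G[v]$. Thus
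\[
 \sum_{v\in\V}(2m-G[v])\,e^{\beta(1-G[v]/u)}\ge6m+3\beta Y .
\]
Take $\beta=u-u/U=u-1+2w>2.9$. The summand is then
$U(1-y_v)e^{y_v}e^{u-G[v]}$, and the right side is $6U+3(\beta-2)Y$. Divide
by $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trace}]
By \eqref{eq:ref}, the hypothesis $J\le0$ gives
\begin{equation}\label{eq:mass}
 \sum_{v\in\V}e^{u-G[v]}\le6+\varepsilon,\qquad
 \varepsilon=3.232q+0.054\sigma .
\end{equation}
To bound $Y$ we may assume $Y\ge0$. Then
$X(u,Y):=3w(u-3+2w)\le\varepsilon$. Note that $X$ is nondecreasing in both
variables.

Let $u\le4.4$. Since $\varepsilon<0.0618<X(u_0,0.086)$, we have $Y\le0.086$.
We improve this by keeping the factor $(1-y)e^y$ for $v=e_3$. By
\eqref{eq:basic}, $y=y_{e_3}$ lies in $[\frac13,1]$, and
\[
 e^{u-C}\bigl(1-(1-y)e^y\bigr)=e^{-Uy}\int_0^yte^t\,dt
 \ge\frac{y^2}2e^{-(U-2/3)y}\ge0.97e^{-U}\ge0.816q .
\]
The first inequality is Jensen's. By log-concavity, the second needs
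checking only at $y=\frac13$ and $y=1$. Hence
$X\le2.416q<0.0462<X(u_0,0.064)$, and $Y\le0.064$.

Let $u\ge4.4$ and $\bar u=\min\{u,7.4\}$. The function $\varepsilon$ is
convex on $[4.4,7.4]$ and decreases afterwards. Its values at $4.4$ and
$7.4$ therefore give $\varepsilon\le0.0373(\bar u-3)$. It follows that
$w\le0.01244\,\bar u/u$ and $Y=uw/(1-2w)\le0.0128\,\bar u$.

Finally, put $\delta_i=G[v_i]-m$, so that $\sum\delta_i=0$. By
\eqref{eq:mass},
\[
 e^{m-A}+\sum e^{-\delta_i}\le(6+\varepsilon)e^Y\le
 \begin{cases}6.47,&u\le4.4,\\6.78,&u\ge4.4.\end{cases}
\]
The sum over $i$ is at least $4$, and at least $3e^{\delta_j/3}$ for each
$j$. Thus $\delta_j\le3\log2.26<2.45$, and $m-A$ is at most $\log2.47$ or
$\log2.78$ in the two cases. By \eqref{eq:basic}, each of these bounds is
below $m/4$ in its case.
\end{proof}

\section{Reduction to diagonal forms}\label{sec:sym}

Let $G'=\diag(A,B,C)$, and mark its invariants with a prime. Hadamard's
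inequality gives $u'\ge u$, so passing to $G'$ preserves the condition
$\alpha\ge1$. This section shows that $Z$ drops by more than the quantity
it is compared with.

\begin{proposition}[Symmetrization]\label{prop:sym}
Let $G$ be reduced, with $u\ge u_0$ and $J(G)\le0$. If $G\ne G'$, then
$J(G')<J(G)$.
\end{proposition}

\begin{proof}
\emph{The decrease of $Z$.} The mean of $G$ over an orbit of the coordinate
sign changes is the value of $G'$ on that orbit. By Jensen's inequality,
each orbit contributes nonnegatively to $Z(G)-Z(G')$. The orbit of
$(1,1,0)$ contributes
\[
 4e^{-A-B}(\cosh2g_3-1)\ge8e^{C-4m}g_3^2,
\]
and likewise for $(1,0,1)$ and $(0,1,1)$. The vectors $\pm v_i$ contribute
$2e^{-m}\sum(e^{-\delta_i}-1)$. Here
$\delta_i=\frac12(\pm g_1\pm g_2\pm g_3)$, with an even number of minus
signs, so
\begin{equation}\label{eq:moments}
 \sum\delta_i^2=\sum g_i^2,\qquad \sum\delta_i^3=3g_1g_2g_3,\qquad
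 \sum\delta_i^4\ge\frac74\sum_{i<j}g_i^2g_j^2 .
\end{equation}
Jensen's inequality in the integral Taylor remainder gives
\[
 e^{-\delta}\ge1-\delta+\frac{\delta^2}2-\frac{\delta^3}6
 +\frac{\delta^4}{24}e^{-\delta/5}.
\]
Since $\delta_i\le2.45$, we obtain
\[
 e^m\bigl(Z(G)-Z(G')\bigr)\ge\sum(1+8e^{A_i-3m})g_i^2-g_1g_2g_3
 +0.089\sum_{i<j}g_i^2g_j^2 .
\]

\emph{The decrease of $Z-J$.} Put $d=u'-u$ and
\[
 \mathcal D=\det G'-\det G=\sum A_ig_i^2-2g_1g_2g_3\ge6u^2d\ge0 .
\]
Lemma~\ref{lem:psi} gives $u'(1+\psi')\ge u(1+\psi)$, so
$\chi-\chi'\le1.009d/u$. The function $\ZF$ is convex and $\sigma$ is
nondecreasing. Therefore $Z-J=\ZF+12q\sigma\chi$ decreases by at most
$12q\tilde\nu d\le e^{-m}k\mathcal D$, where
\[
 \tilde\nu=\nu+\sigma(u)\Bigl(0.009+\frac{1.009}u\Bigr),\qquad
 k=\frac{2\tilde\nu e^Y}{u^2}.
\]
We are free to enlarge $k$. With $\mu_i=1-kA_i+8e^{A_i-3m}$, we have shown
that
\[
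 e^m\bigl(J(G)-J(G')\bigr)\ge
 \sum\mu_ig_i^2+0.089\sum_{i<j}g_i^2g_j^2-(1-2k)g_1g_2g_3 .
\]
Apply AM--GM to $\mu_1g_1^2+0.089g_2^2g_3^2$ and its two analogues. The
right side is then positive for $(g_1,g_2,g_3)\ne0$, provided that
\begin{equation}\label{eq:crit}
 \mu_i>0,\qquad 0.596\sum\sqrt{\mu_i}>|1-2k| .
\end{equation}

\emph{Verification of \eqref{eq:crit}.} For $u\le4.4$,
Corollary~\ref{cor:trace} gives $k\le k_0:=2.178/u^2$ and $km\le0.56$.
Replace $k$ by $k_0$ in $\mu_i$ and minimize over $A_i$. This gives
\[
 \mu_i\ge1-k_0\bigl(3(u+0.064)-1+\log(k_0/8)\bigr)\ge0.024,
\]
because the middle expression increases with $u$. For $u\ge4.4$ the
corollary gives
\[
 km\le1.0128\,e^{0.0128\min\{u,7.4\}}p(u),\qquad
 p(u)=0.018+\frac{3.9654}u-\frac{8.8792}{u^2}.
\]
We have $p\le0.4608$ everywhere. Also $p$ decreases for $u\ge5$, with
$p(5)<0.456$, $p(6)<0.433$ and $p(6.5)<0.418$. Hence $km\le0.499$ for
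$u\ge4.4$, and $km\le0.466$ for $u\ge6.5$.

The three rows of Table~\ref{tab:cases} therefore cover all cases. In the
first two we enlarge $k$ to $\kappa/m$, so that $\mu_i\ge1-2\kappa$ by
\eqref{eq:basic}. In every row $km\le\kappa$. Since $A\ge\frac34m$,
\[
 \mu_i\ge\mu,\qquad \mu_i+\mu_j\ge2-3.25\kappa\quad(i\ne j),\qquad
 \mu_1+\mu_2+\mu_3\ge3-4\kappa .
\]
Karamata's inequality for the increasing concave square root yields
\[
 \sum\sqrt{\mu_i}\ge\Sigma:=\sqrt\mu+\sqrt{2-3.25\kappa-\mu}+\sqrt{1-0.75\kappa}.
\]
For the last column, use $m\le6.59$ in the second row and $m\le4.464$ in
the third. The last two columns prove \eqref{eq:crit}.
\end{proof}

\begin{table}[ht]\centering
\caption{The three cases of \eqref{eq:crit}.}\label{tab:cases}
\begin{tabular}{lcccc}\toprule
Case&$\kappa$&$\mu$&$0.596\,\Sigma\ge$&$|1-2k|\le$\\\midrule
$u\ge6.5$&$0.466$&$0.068$&$1.02$&$1$\\
$u\le6.5$, $km\le0.499$&$0.499$&$0.002$&$0.86$&$0.85$\\
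$u\le4.4$, $km>0.499$&$0.56$&$0.024$&$0.781$&$0.777$\\\bottomrule
\end{tabular}
\end{table}

\section{Diagonal forms and the theta theorem}\label{sec:diag}

Three statements about diagonal forms finish the theta problem. The first
applies wherever the correction term in $J$ is locally independent of the
lattice.

\begin{proposition}[Diagonal local minima]\label{prop:diag}
Let $G$ be reduced and diagonal, with $u\ge u_0$ and $A\ge2.8$. Suppose that
$G$ locally minimizes $Z$ among diagonal forms of the same determinant. Then
$G=\diag(u,u,2u)$ or $G=\rho uI$.
\end{proposition}

The second covers the remaining forms, and the third compares the two
candidates.

\begin{proposition}[Diagonal forms near FCC]\label{prop:near}
Let $G$ be reduced and diagonal, with $u\ge4.4$ and $0<\psi\le0.009$. Then
$J(G)>0$.
\end{proposition}

\begin{proposition}[The BCC--FCC gap]\label{prop:gap}
For $u>u_0$ we have $\ZB(u)-\ZF(u)>0.108\,q\,\sigma(u)$.
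\end{proposition}

\subsection{Two convexity arguments}
We first show that $A=B$. This places $G$ on the Bain path \cite{Bain} from
BCC to FCC. We then exclude the interior of that path.

\begin{proof}[Proof of Proposition~\ref{prop:diag}]
\emph{Step 1: $A=B$.} We have $1+Z=P_2+P_3$, where
$P_j=\prod_i\theta_j(A_i)$ and
\[
 \theta_2(a)=\sum_{n\in\Z}e^{-a(n+1/2)^2},\qquad
 \theta_3(a)=\sum_{n\in\Z}e^{-an^2}.
\]
Put $\phi_j=-a\theta_j'/\theta_j$. Jacobi's product formulas give
\[
 \phi_2(a)=\frac a4+\sum_{n\ge1}\frac a{2\cosh^2(na)},\qquad
 \phi_3(a)=\sum_{n\ge1\text{ odd}}\frac a{2\cosh^2(na/2)} .
\]
The second derivative of $y/\cosh^2y$ has the sign of
$y(3\tanh^2y-1)-2\tanh y$, which is positive for $y\ge1.4$. Freeze $P_2,P_3$
at their values at $G$. Then $\Phi=P_2\phi_2+P_3\phi_3$ is strictly convex
on $[2.8,\infty)$.

The Lagrange condition is $\Phi(A)=\Phi(B)=\Phi(C)$, so two of the entries
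coincide. If $A<B=C$, then $\Phi'(B)>0$. The second derivative of $Z$ along
$\diag(A,Be^t,Be^{-t})$ at $t=0$ is then $-2B\Phi'(B)<0$, a contradiction.
Hence $A=B\le C\le2A$.

\emph{Step 2: the Bain path.} Consider the forms $\diag(A,A,C)$. Put
$\delta=C-A$, and for $x\in\Lambda$ put $\omega_x=e^{-G[x]}$ and
$j_x=(x_1^2-x_3^2)_+$. At fixed determinant, $dZ/d\delta$ is a positive
multiple of $\sum(Ax_1^2-Cx_3^2)\omega_x$. Pairing $x$ with $(x_3,x_2,x_1)$
shows that this sum is $\delta F$, where
\[
 F(A,C)=\sum_{x\in\Lambda}
 \Bigl(Aj_x^2\int_0^1e^{-tj_x\delta}\,dt-x_3^2\Bigr)\omega_x .
\]
By cubic symmetry FCC is critical at every scale, so $F=0$ on the ray
$C=2A$.

Suppose that our minimizer has $A<C<2A$. Then $F$ vanishes there too. Follow
the \emph{tangent line} to the curve $A^2C=\mathrm{const}$ from the
minimizer until it meets the ray $C=2A$. With $\delta$ as parameter, and
primes now denoting derivatives,
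\[
 A'=-\tau,\qquad C'=1-\tau,\qquad m'=\tfrac14(1-3\tau)\in[0,0.1],
\]
for a constant $\tau\in[\frac15,\frac13]$. On this segment
$A\ge m>3.74$ and $C\ge\frac43m$.

We claim that $e^mF$ is strictly convex on the segment. Since it vanishes at
both ends, the claim gives $F'<0$ at the initial point. That point is then
a strict local maximum of $Z$ along the Bain path, a contradiction.

To prove the claim, note that the vectors with $|x|\le1$ contribute
\[
 \int_0^1(A+t\delta-1)e^{m-A-t\delta}\,dt-1
\]
to $\frac12e^mF$. The second derivative of this expression is
$e^{m-A}\int_0^1f(t)e^{-t\delta}\,dt$, where
\[
 f(t)=(A-3+t\delta)(t_0-t)^2+2m'(t_0-t),\qquad
 t_0=\tfrac14(1+\tau)\in[0.3,\tfrac13].
\]
On $[0,t_0]$ we have $f\ge0$, with integral at least $0.74\cdot0.009>0.006$.
Beyond $t_0$ we have $f(t_0+r)\ge0.74r^2-0.2r$, whose negative part has
integral below $0.003$. So all partial integrals $\int_0^tf$ are
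nonnegative. Integration by parts and $3A+\delta=4m$ now give
\[
 e^\delta\int_0^1fe^{-t\delta}\,dt\ge\int_0^1f\,dt
 \ge\frac{A-3}9+\frac\delta{12}-0.04\ge\frac{4m-9}{27}-0.04>0.18 .
\]

For the other vectors, put $\beta_x=m'+\tau(x_1^2+x_2^2)-(1-\tau)x_3^2$,
which is the slope of $m-G[x]$. For any affine function $\ell$ of $\delta$,
\[
 (Ae^\ell)''=(A\ell'^2-2\tau\ell')e^\ell\ge-\frac{\tau^2}Ae^\ell\ge-0.03e^\ell .
\]
It follows that
\begin{equation}\label{eq:bain}
 e^{C-m}\bigl(\tfrac12e^mF\bigr)''\ge0.18
 -\frac12\sum_{|x|>1}(x_3^2\beta_x^2+0.03j_x^2)\,e^{C-G[x]} .
\end{equation}
Table~\ref{tab:bain} bounds the subtracted terms, grouped under sign changes
and $x_1\leftrightarrow x_2$. Its last row uses the shell mean $|x|^2/3$ of
$x_3^2$, together with
$\sum_{|x|\ge2}|x|^6e^{-3.74(|x|^2-2)}<0.35$. The entries add up to
$0.161<0.18$, which proves the claim.
\end{proof}

\begin{table}[ht]\centering
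\caption{The terms subtracted in \eqref{eq:bain}.}\label{tab:bain}
\begin{tabular}{lcccc}\toprule
$x$&Number&$|x_3\beta_x|\le$&$e^{C-G[x]}\le$&Total $\le$\\\midrule
$(1,1,0)$&4&$0$&$1$&$0.060$\\
$(1,0,1)$&8&$1/2$&$e^{-m}$&$0.024$\\
$\frac12(3,1,1)$&16&$1/3$&$e^{-m}$&$0.033$\\
$\frac12(1,1,3)$&8&$2.4$&$e^{-7m/3}$&$0.004$\\
$(1,1,1)$&8&$0.3$&$e^{-2m}$&$0.001$\\
$|x|\ge2$&&$0.8|x_3||x|^2$&$e^{-m(|x|^2-2)}$&$0.039$\\\bottomrule
\end{tabular}
\end{table}

\subsection{The two cubic lattices}
Near FCC we keep two shells. At BCC we differentiate the two reference
series.

\begin{proof}[Proof of Proposition~\ref{prop:near}]
By Lemma~\ref{lem:psi}, $\bar n=u(1+\psi)$. Write
\[
 A=\bar n+2x-h,\qquad B=\bar n+2x+h,\qquad C=2\bar n-8x,
\]
where $x,h\ge0$ because $G$ is reduced. On the $n$th shell of
$\diag(u,u,2u)$, the mean of $G$ is $n\bar n$. The first two shells
contribute $12e^{-\bar n}K_1$ and $6e^{-2\bar n}K_2$ to $Z$, where
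\[
 K_1=\tfrac13(2e^x+e^{-2x}\cosh h),\qquad K_2=\tfrac13(e^{8x}+2e^{-4x}).
\]
Use Jensen's inequality on the other shells, and then $e^y\ge1+y$. This
gives
\begin{equation}\label{eq:two}
 \frac J{12q}\ge\log K_1+\frac q2e^{-2u\psi}(K_2-1)-(\nu u+\sigma)\psi .
\end{equation}

Put $\xi=x/\bar n$, $z=(1-4\xi)h^2$ and $t=u/\bar n$. The equation
$ABC=2u^3$ reads
\[
 12\xi^2+16\xi^3+z/\bar n^2=1-t^3\le0.02653 .
\]
Thus $\xi\le0.0457$ and $x\le0.0462u$. Since $3t(1-t)\le1-t^3$, we also get
\begin{equation}\label{eq:psi}
 u^2\psi\le4.244x^2+z/3 .
\end{equation}

Let $u\le7.4$, so that $x<0.35$ and $z<1.5$. Taylor polynomials of odd
degree lie below the exponential. Hence $K_2-1\ge16x^2(1+\frac43x)$ and
\[
 \tfrac13(2e^x+e^{-2x})\ge1+y,\qquad
 y=x^2\Bigl(1-\frac x3\Bigr)\Bigl(1+\frac{x^2}4\Bigr)\le x^2\Bigl(1-\frac x6\Bigr).
\]
Also $K_1\ge(1+y)\bigl(1+h^2/(2+4e^{3x})\bigr)$. Use
$\log(1+r)\ge r-r^2/2$ for the first factor and $\log(1+r)\ge r/(1+r/2)$
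for the second. We find
\[
 \log K_1\ge x^2\Bigl(1-\frac x3-\frac{x^2}4\Bigr)+\frac z{11.5},
\]
because $(1-4\xi)(2+4e^{3x})\le(1-4\xi)(2+4e^{22.4\xi})\le10.75$, the middle
expression being increasing on $[0,0.0457]$.

Insert these bounds and \eqref{eq:psi} into \eqref{eq:two}. The coefficient
of $z$ is at least
\[
 \frac1{11.5}-\frac{2.014u-4.4}{3u^2}\ge\frac1{11.5}-0.077>0 .
\]
The coefficient of $x^2$ decreases with $x$, so we evaluate it at
$x=0.0462u$. There $8e^{-2u\psi}(1+\frac43x)\ge9.3$, and the coefficient is
at least $P(u)/u^2$, where
\[
 P(u)=u^2-0.0154u^3-0.00054u^4+8u^2e^{-u}-4.244(2u-4.4).
\]
On $[4.4,7.4]$ we have $P''\ge0.9$, while $P(5.5)>0.17$ and
$|P'(5.5)|<0.13$. So $P>0$, and $J>0$.

At $u=7.4$ the same bounds give $\log K_1\ge0.2u^2\psi=1.48u\psi$. For a
fixed lattice, $\log K_1$ is a convex function of $u$ that vanishes at $0$.
Therefore $\log K_1\ge1.48u\psi>(\nu u+3)\psi$ for all $u\ge7.4$, and
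\eqref{eq:two} again gives $J>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Poisson summation reads
\begin{equation}\label{eq:poisson}
 \Theta(\alpha,L)=\alpha^{-3/2}\Theta(1/\alpha,L^*).
\end{equation}
So $g(u)=e^u(\ZB-\ZF)$ vanishes at $u_0$. The FCC terms contribute at least
$6q$ to $g'$. The BCC terms with $n\ge8$ contribute at least $-2.6q$, since
their ratio to $q$ is smallest at $u_0$. Hence
\[
 g'(u)\ge0.44e^{0.055u}-1.56e^{-0.2599u}+3.4e^{-u}.
\]
The right side increases on $[u_0,\infty)$. It exceeds $0.05$ at $u_0$ and
$0.11$ at $4.5$. Thus $g(u)>0.108(u-4.4)_+$ for $u>u_0$.
\end{proof}

\subsection{Assembly of the theta theorem}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
We first check that $J$ attains its infimum over $\alpha\ge1$ and $L$. If
the infimum is zero, it is attained at FCC. Otherwise, consider a nonempty
set $\{J\le-c\}$ with $c>0$. On it $u$ is bounded, since
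$J\ge-\ZF-0.324q$. The sum $Z$ is bounded as well, so nonzero lattice
vectors have lengths bounded away from zero. The set is compact by Mahler's
criterion.

Let $G$ be a reduced form of any minimizer, so that $J(G)\le0$. By
Proposition~\ref{prop:sym}, $G$ is diagonal, and by
Corollary~\ref{cor:trace}, $A>2.8$. If $u\ge4.4$ and $\psi\le0.009$, then
Proposition~\ref{prop:near} gives $\psi=0$. In every other case, $J-Z$ is
constant near $G$ at fixed $u$, and Proposition~\ref{prop:diag} shows that
$G$ represents FCC or BCC. Proposition~\ref{prop:gap} excludes BCC unless
$\alpha=1$, and then $J=0$ by \eqref{eq:poisson}. So $\min J=0$, and the
minimizers are those stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
For $\alpha\ge1$ this is contained in Theorem~\ref{thm:quant}. For
$\alpha<1$, apply that case to $(1/\alpha,L^*)$ and use
\eqref{eq:poisson}.
\end{proof}

\section{Global Epstein comparison}\label{sec:eps}

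The Mellin integral of $\Theta$ includes the scales $\alpha<1$, where other
lattices can beat FCC. By duality, this loss is a loss of $L^*$ against BCC
at scales $\alpha>1$. Theorem~\ref{thm:quant} bounds it for all $L$. Near
FCC we need a bound proportional to $\psi$, and this is the main estimate of
the section. Put
\[
 R(\alpha)=-\alpha\,\partial_\alpha\Theta(\alpha,\BCC)
 -5.88\,b^2e^{-b}(1.074-0.037b),\qquad b=5.04\alpha .
\]

\begin{proposition}[Dual estimate]\label{prop:dual}
Let $\alpha\ge1$. Then $R(\alpha)\ge0$. If $\psi(L)\le0.009$, then
\[
 \Theta(\alpha,L^*)-\Theta(\alpha,\BCC)\ge-1.09\,\psi(L)R(\alpha).
\]
\end{proposition}

\subsection{Two shells of the dual lattice}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
Since $\rho u\le b$, the first two shells give
$-\alpha\,\partial_\alpha\Theta(\alpha,\BCC)\ge6be^{-b}(e^{b/4}+1)$. For
$b\ge5.04$ we have $e^{b/4}+1\ge0.87b\ge0.98b(1.074-0.037b)$. Hence $R\ge0$.

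Choose $S$ attaining $\psi=\psi(L)$. Put $P=(S^TS)^{-1}$ and
$\epsilon=\frac13\tr P-1\ge0$. Then $(\alpha,L^*)$ is represented by the
form $\rho uP$ on $\Lambda$. The eigenvalues $\lambda_i$ of $S^TS$ satisfy
\[
 \prod(1-\lambda_i)=3(\epsilon-\psi),\qquad
 \sum(1-\lambda_i)^2=12\psi+9\psi^2-6\epsilon .
\]
If $\epsilon>1.09\psi$, AM--GM would give
$3(\epsilon-\psi)\le(1.85\psi)^{3/2}\le0.24\psi$, which is absurd. So
$\epsilon\le1.09\psi<0.01$.

Write $P=(1+\epsilon)(I+T)$, so that $\tr T=0$, and put
\[
 \eta=1-\det(I+T)=1-(1+\epsilon)^{-3}\in[2.94\epsilon,\,0.0295].
\]
Three reals $z_i$ with $\sum z_i=0$ and $\sum z_i^2\le6\zeta^2$, where
$\zeta\ge0$, satisfy $|z_i|\le2\zeta$ and $\sum z_i^3\le\zeta\sum z_i^2$.
Define $\zeta$ by $\tr T^2=6\zeta^2$. Then $\zeta<1$, because $I+T$ is
positive definite. Also
$\eta=\frac12\tr T^2-\frac13\tr T^3\ge3\zeta^2-2\zeta^3$. Hence
$\zeta\le0.103$.

Let $t_i$ be the diagonal entries of $T$, let $d_i$ be the off-diagonal
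entry opposite $t_i$, and put $O=\sum d_i^2\le3\zeta^2$. Then
$\eta=\eta_1+\eta_2$, where
\[
 \eta_1=\tfrac12\sum t_i^2-\tfrac13\sum t_i^3\ge0,\qquad
 \eta_2=\sum(1+t_i)d_i^2-2d_1d_2d_3\ge0 .
\]
The bound on $\zeta$ yields
\[
 \sum t_i^3\le0.222\eta_1,\qquad |d_1d_2d_3|\le0.0344\,O,\qquad
 \eta_2\le1.275\,O .
\]

We compare the form $a(I+T)$ with $aI$ shell by shell, where
$a=\rho u(1+\epsilon)\in[4.98,b]$. Every shell difference is nonnegative by
Jensen's inequality. Put $f(a)=a^2e^{-a}(1.074-0.037a)_+$, which is
nonincreasing for $a\ge2$. The cubic Taylor bound and \eqref{eq:moments}
show that the shells $\{\pm e_i\}$ and $\{\pm v_i\}$ contribute at least
\begin{align*}
 2a^2e^{-a}\Bigl(\eta_1-\frac{a-2}6\sum t_i^3\Bigr)_+&\ge2f(a)\eta_1,\\
 a^2e^{-3a/4}(O-a\,d_1d_2d_3)_+&\ge\frac{e^{a/4}}{1.074}f(a)\,O\ge2f(a)\eta_2,
\end{align*}
respectively. By the convexity of $\Theta(\cdot,\BCC)$, we conclude that
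\[
 \Theta(\alpha,L^*)\ge\Theta\bigl((1+\epsilon)\alpha,\BCC\bigr)+5.88\,\epsilon f(b)
 \ge\Theta(\alpha,\BCC)-\epsilon R(\alpha).\qedhere
\]
\end{proof}

\subsection{Assembly of the Epstein theorem}
On $\alpha\ge1$ consider the three functions
\[
 \Delta=\ZB-\ZF,\qquad \gamma=0.108\,q\,\sigma,\qquad r=0.00981\,R .
\]
We know that $\Delta\ge\gamma\ge0$ and $r\ge0$. Put
\[
 I_+(f)=\int_1^\infty f(\alpha)\,\alpha^{1/2}\,d\alpha,\qquad
 I_-(f)=\int_1^\infty f(\alpha)\,\frac{d\alpha}\alpha .
\]
Appendix~\ref{app} gives the following values, each with error less than
$2$:
\begin{equation}\label{eq:six}
\begin{array}{c|ccc}
 &\Delta&\gamma&r\\\hline
10^6I_+&1118&398&647\\
10^6I_-&562&209&367
\end{array}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:epstein}]
Let $D=\Theta(\cdot,L)-\Theta(\cdot,\FCC)$ and
$D^*=\Theta(\cdot,L^*)-\Theta(\cdot,\BCC)$. The Mellin transform and
\eqref{eq:poisson} give
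\[
 \mathcal E:=\frac{\Gamma(s)}{\pi^s}\bigl(E(L,s)-E(\FCC,s)\bigr)
 =\int_1^\infty\bigl(D\,\alpha^{s-1}+D^*\alpha^{1/2-s}\bigr)\,d\alpha .
\]
We have $D\ge0$ on $[1,\infty)$ and $s>3/2$. Therefore
$\mathcal E\ge I_+(D)-I_-(f)$ whenever $f\ge0$ and $D^*\ge-f$.

Put $\lambda=\chi(L)/0.009\in(0,1]$ and
$\lambda^*=\chi(L^*)/0.009\in[0,1]$. Theorem~\ref{thm:quant}, applied to $L$
and to $L^*$, gives
\[
 D\ge\lambda\gamma,\qquad D^*\ge-(\Delta-\lambda^*\gamma).
\]
We distinguish three cases and use \eqref{eq:six} in each.

If $\lambda=\lambda^*=1$, then
$\mathcal E\ge I_+(\gamma)+I_-(\gamma)-I_-(\Delta)>0$.

If $\lambda<1$, Proposition~\ref{prop:dual} gives $D^*\ge-\lambda r$. Hence
$\mathcal E\ge\lambda\bigl(I_+(\gamma)-I_-(r)\bigr)>0$.

If $\lambda^*<1$, the same proposition applied to $L^*$ gives
$D\ge\Delta-\lambda^*r$. Hence
\[
 \mathcal E\ge I_+(\Delta)-I_-(\Delta)
 -\lambda^*\bigl(I_+(r)-I_-(\gamma)\bigr)>0 .\qedhere
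\]
\end{proof}

\appendix
\section{Evaluation of the six integrals}\label{app}

Take $a=3/2$ for $I_+$ and $a=0$ for $I_-$. With
$\Gamma(a,x)=\int_x^\infty e^{-t}t^{a-1}\,dt$ we have
$I_\pm(e^{-x\alpha})=x^{-a}\Gamma(a,x)$. The recurrence
$\Gamma(a+1,x)=a\Gamma(a,x)+x^ae^{-x}$ reduces all the values we need to the
tabulated functions $\Gamma(0,x)=E_1(x)$ and
$\Gamma(\frac12,x)=\sqrt\pi\operatorname{erfc}\sqrt x$.

Summing over shells gives Table~\ref{tab:int}, and hence the column of
$\Delta$ in \eqref{eq:six}. As a check, the sums $I_+(\ZF)+I_-(\ZB)$ and
$I_+(\ZB)+I_-(\ZF)$ agree to within $10^{-6}$ with the values $0.1133598$
and $0.1139155$ in \cite[Table~2]{QCHL}.

\begin{table}[ht]\centering
\caption{Integrals of the reference sums, to within $5\cdot10^{-7}$.}\label{tab:int}
\begin{tabular}{lcccc}\toprule
&First shell&Second shell&Other shells&Total\\\midrule
$I_+(\ZB)$&0.0569098&0.0089711&0.0000609&0.0659418\\
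$I_+(\ZF)$&0.0645165&0.0002930&0.0000147&0.0648242\\
$I_-(\ZB)$&0.0414862&0.0069960&0.0000533&0.0485355\\
$I_-(\ZF)$&0.0477125&0.0002481&0.0000132&0.0479738\\\bottomrule
\end{tabular}
\end{table}

Since $\sigma=(u-4.4)_+-(u-7.4)_+$, we have
\[
 I_\pm(\gamma)=0.108\,u_0^{-a}\bigl(W(4.4)-W(7.4)\bigr),\qquad
 W(x)=\Gamma(a+1,x)-x\Gamma(a,x).
\]
The bracket is $0.030888-0.001869$ for $a=3/2$, and $0.001999-0.000066$ for
$a=0$.

Finally, $\ZB(u_0)=0.231537$, and integration by parts gives
\begin{multline*}
 I_\pm(R)=\bigl(\ZB(u_0)+aI_\pm(\ZB)\bigr)\\
 -5.88\cdot5.04^{-a}\bigl(1.074\,\Gamma(a+2,5.04)-0.037\,\Gamma(a+3,5.04)\bigr).
\end{multline*}
This is $0.33045-0.26450$ for $a=3/2$, and $0.23154-0.19414$ for $a=0$.
Multiplying by $0.00981$ gives the last column of \eqref{eq:six}.

\begin{thebibliography}{99}
\bibitem{Bain} E.~C. Bain, \emph{The nature of martensite}, Trans. AIME
\textbf{70} (1924), 25--46.
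\bibitem{BS} E.~S. Barnes and N.~J.~A. Sloane, \emph{The optimal lattice
quantizer in three dimensions}, SIAM J. Algebraic Discrete Methods
\textbf{4} (1983), 30--41.
\bibitem{Bet} L. B\'etermin, \emph{Local optimality of cubic lattices for
interaction energies}, Anal. Math. Phys. \textbf{9} (2019), 403--426.
\bibitem{BP} L. B\'etermin and M. Petrache, \emph{Dimension reduction
techniques for the minimization of theta functions on lattices}, J. Math.
Phys. \textbf{58} (2017), 071902.
\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Low-dimensional
lattices. VI. Voronoi reduction of three-dimensional lattices}, Proc. Roy.
Soc. London Ser. A \textbf{436} (1992), 55--68.
\bibitem{Enn} V. Ennola, \emph{On a problem about the Epstein
zeta-function}, Proc. Cambridge Philos. Soc. \textbf{60} (1964), 855--875.
\bibitem{FS} M. Faulhuber and S. Steinerberger, \emph{Optimal Gabor frame
bounds for separable lattices and estimates for Jacobi theta functions},
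J. Math. Anal. Appl. \textbf{445} (2017), 407--422.
\bibitem{LW} S. Luo and J. Wei, \emph{On Sarnak--Str\"ombergsson
conjecture}, arXiv:2609.17356.
\bibitem{LW4} S. Luo and J. Wei, \emph{On minima of theta and Epstein zeta
functions in dimension four}, arXiv:2609.37615.
\bibitem{Mon} H.~L. Montgomery, \emph{Minimal theta functions}, Glasgow
Math. J. \textbf{30} (1988), 75--85.
\bibitem{MN} C.~B. Muratov and M. Novaga, \emph{BCC optimality for the
three-dimensional Coulomb lattice energy}, arXiv:2610.29732.
\bibitem{QCHL} Z. Qiu, X. Cheng, H. Hao and J. Liu, \emph{Body-centred cubic
and face-centred cubic lattices as minimizers of the three-dimensional
Epstein zeta function}, arXiv:2612.01679.
\bibitem{SS} P. Sarnak and A. Str\"ombergsson, \emph{Minima of Epstein's
zeta function and heights of flat tori}, Invent. Math. \textbf{165} (2006),
115--151.
\bibitem{Sel} E. Selling, \emph{Ueber die bin\"aren und tern\"aren
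quadratischen Formen}, J. Reine Angew. Math. \textbf{77} (1874), 143--229.
\end{thebibliography}
\end{document}
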